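\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\hh}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\bg}{\mathbf g}
\newcommand{\ez}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Lattice points in Cygan--Kor\'anyi balls via decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\bf Abstract.}
Let $\cE_q(t)$ be the error term in the count of integer points in the Cygan--Kor\'anyi ball of radius $t$ on the Heisenberg group $\hh^q$. Gath conjectured that its optimal order is $2q-1$ for $q\ge2$. Mao and Yang recently obtained the exponent $2q-1+241/753$ for $q\ge4$, while the recorded exponents for $q=3$ and $q=2$ are $16/3$ and $4$. We prove that
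$$|\cE_q(t)|\lesssim_\ez t^{2q-1+5/21+\ez}\qquad\text{for every } q\ge2 .$$
This corresponds to the exponent $13/42$ in the Gauss circle problem, so it is stronger than a transfer of the existing circle estimates would give. The proof applies a weighted decoupling inequality for the moment curve on the space of planar lattices and on a space of polynomial phases.

\section{Introduction}

The Gauss circle problem asks whether
$$P_2(x):=\#\{m\in\zz^2:|m|^2\le x\}-\pi x$$
is $O_\ez(x^{\theta+\ez})$ with $\theta=1/4$. Developing the method of Iwaniec and Mozzochi \cite{IM88}, Huxley \cite{Hux03} reached $\theta=131/416$. With the help of Fourier restriction theory, this was lowered to $0.31448\ldots$ by Li and Yang \cite{LY23}, and recently to $209/670=0.31194\ldots$ by Cen, Gao, Zhang and Zhang \cite{CGZZ26}.

We study the counterpart of this problem on the Heisenberg group $\hh^q=\rr^{2q}\times\rr$, whose multiplication is
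$$(v,w)\circ(v',w')=(v+v',\,w+w'+2\langle\mathbf Jv,v'\rangle),$$
with $\mathbf J$ the standard symplectic matrix. The Cygan--Kor\'anyi norm $(|v|^4+w^2)^{1/4}$ is homogeneous under the dilations $(v,w)\mapsto(tv,t^2w)$. Its balls and their lattice point error term are
$$\cB_t:=\{(v,w):|v|^4+w^2\le t^4\},\qquad
\cE_q(t):=\#(\zz^{2q+1}\cap\cB_t)-\vol(\cB_1)\,t^{2q+2}.$$
By the optimal order of $\cE_q$ we mean $\inf\{\kappa:\cE_q(t)=O(t^\kappa)\}$.

Garg, Nevo and Taylor \cite{GNT15} showed that the optimal order is at most $2q$, and Gath \cite{Gat17} showed that equality holds for $q=1$. For $q\ge3$, Gath \cite{Gat22} proved $\cE_q(t)=O(t^{2q-1+1/3})$ and found that $\cE_q(t)$ has size $t^{2q-1}$ in mean square. He then proposed the following.

\begin{conjecture}[Gath \cite{Gat22}]\label{conj}
For $q\ge2$, the optimal order of $\cE_q$ equals $2q-1$.
\end{conjecture}

A remark in \cite{Gat22} states, without proof, that Huxley's method gives the exponent $2q-1+27/104$ for $q\ge3$. Mao and Yang \cite{MY26} proved
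\begin{equation}\label{MY}
\cE_q(t)=O\big(t^{2q-1+\frac{241}{753}}\big)\quad(q\ge4),\qquad \cE_3(t)=O\big(t^{\frac{16}3}\log t\big),
\end{equation}
and suggested that the method of \cite{LY23} might replace $241/753$ by $0.2579\ldots$. For $q=2$, Mao \cite{Mao26} removed a logarithm from the bound of \cite{GNT15} and obtained $\cE_2(t)=O(t^4)$.

\subsection{Main result}

We improve all of these upper bounds for $q\ge2$.

\begin{theorem}\label{mainT}
Let $q\ge2$ be an integer and $\ez>0$. Then, for all $t\ge10$,
$$|\cE_q(t)|\le{\bf C}_{q,\ez}\;t^{2q-1+\frac5{21}+\ez}.$$
\end{theorem}

\begin{remark}
(1) The excess over the conjectured order is $5/21\approx0.2381$. The proved excesses quoted above are $241/753\approx0.3201$ for $q\ge4$, $1/3$ for $q=3$, and $1$ for $q=2$.

(2) A circle exponent $\theta$ corresponds to the excess $4\theta-1$. Even a lossless transfer of \cite{CGZZ26} would therefore give only $83/335\approx0.2478$. Our planar input, Lemma \ref{psiL}, has the strength $\theta=13/42$ and is uniform over arithmetic progressions. It is proved here in full.

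(3) We do not prove Conjecture \ref{conj}. For $q\ge3$, our reduction shows that it would follow from Lemma \ref{psiL} with $1/2$ in place of $13/21$.
\end{remark}

\subsection{The methods}

Mao and Yang slice $\cB_t$ by the hyperplanes $w=\text{const}$ and use Landau's formula, whose remainder is too large when $q=2$. We slice by lines parallel to the centre and, as in \cite{Gat22}, expand the number of representations by $2q$ squares as a divisor sum. With $R=t^2$, this leads to sums of $e^{2\pi iR|v|}$ over planar lattice vectors of length about $H\lesssim R^{2/5}$.

For $H\le R^{2/7}$ we cut such a sum into short Weyl sums and use Vinogradov's mean value theorem, as do Heath-Brown \cite{HB17} and the authors of \cite{CGZZ26}. Those papers control the distribution of the Taylor coefficients by counting pairs. We control it by a further use of decoupling (Lemma \ref{samp}). The frequency decomposition in this step is modelled on the restricted projection theorem of Gan, Guo and Wang \cite{GGW24}.

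For $H\ge R^{2/7}$ we regard the sum as one value of a function on the space of lattices with a character, and we bound a weighted twelfth moment of this function. The invariant measure takes over the role of the Farey dissection in \cite{IM88,Hux03}. Because the circle is rotation invariant, no second spacing problem arises.

Both arguments rest on the theorem of Bourgain, Demeter and Guth \cite{BDG16}, iterated over scales in the spirit of Pramanik and Seeger \cite{PS07}. Our weights are a variant of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW20}; see \cite{MO25} for related work on tangencies of circles.

\smallskip
\noindent{\it Notation.} We write $e(u)=e^{2\pi iu}$, $\psi(u)=u-[u]-\frac12$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. The \emph{spectrum} of a function is the support of its Fourier transform. We fix a small $\ez>0$, and then a large integer $K$ depending on $\ez$ and on the fixed cutoff functions. The parameter $R$ is assumed large in terms of all of these. Constants in $O$, $\lesssim$, $\sim$ may depend on $q,\ez,K$ and the cutoffs, but those in $O_*(\cdot)$ and those denoted $C_\ez$ are \emph{independent of $K$}. Finally, $A\lessapprox B$ means $A\lesssim R^{C\ez}B$ with $C$ absolute.

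\section{Proof of the main result}

\subsection{Slicing along the centre}

Put $R=t^2$, $g(x)=(R^2-x^2)_+^{1/2}$ and $r_{2q}(m)=\#\{v\in\zz^{2q}:|v|^2=m\}$.

\begin{lemma}\label{sq}
Let $q\ge2$. There are numbers $b(d,a)$, for $d\ge1$ and $0\le a<d$, such that $\sum_a|b(d,a)|\lesssim d^{1-q}$, $\sum_{d,a}b(d,a)/d=1$, and
$$r_{2q}(m)=\frac{\pi^q}{\Gamma(q)}m^{q-1}\sum_{d,a}b(d,a)\mathbf 1_{m\equiv a\,(d)}+O(m^{q-2})\qquad(m\ge1).$$
For $q=2$ we have $b(d,0)=8\pi^{-2}(1-4\cdot\mathbf 1_{4\mid d})/d$, and $b(d,a)=0$ for $a\ne0$.
\end{lemma}

\begin{proof}
For $q=2$ this is Jacobi's four-square theorem. For $q\ge3$ we use the classical formula (see \cite{Har20} and \cite[\S7.4]{Ran77})
$$r_{2q}(m)=\frac{\pi^q}{\Gamma(q)}m^{q-1}\sum_{k\ge1}\sum_{\substack{j\bmod k\\(j,k)=1}}\Big(\frac1k\sum_{l\bmod k}e\Big(\frac{jl^2}k\Big)\Big)^{2q}e\Big(-\frac{jm}k\Big)+O(m^{q/2}).$$
The error term is absent for $q=3$, and it is $O(m^{q-2})$ for $q\ge4$. By the evaluation of Gauss sums, the $2q$-th power equals $\omega_kk^{-q}e(ja_k/k)$, where $\omega_k$ and $a_k\in\zz$ do not depend on $j$, $\omega_1=1$ and $|\omega_k|\le2^q$. The sum over $j$ is thus a multiple of a Ramanujan sum, namely
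$$\omega_kk^{-q}\sum_{d\mid k}d\,\mu(k/d)\mathbf 1_{m\equiv a_k\,(d)}.$$
Collect the terms with the same $d$ and use $\sum_{d\mid k}\mu(k/d)=\mathbf 1_{k=1}$.
\end{proof}

\begin{lemma}\label{slice}
We have
$$\cE_q(t)=-2\sum_{0<m\le R}r_{2q}(m)\psi(g(m))+
\begin{cases}O(R^{q-1/2}),&q\ge3,\\ O(R^{29/18}\log R),&q=2.\end{cases}$$
\end{lemma}

\begin{proof}
Above each $v\in\zz^{2q}$ with $|v|^2=m\le R$, the ball contains $2g(m)-2\psi(g(m))$ integer points. Also $\vol(\cB_t)=2\int g(|v|^2)\,dv$. So we must compare $\sum_vg(|v|^2)$ with the corresponding integral.

Let $Y=R^{2/3}$ and take $\zeta\in C_c^\infty((-1,1))$ equal to $1$ near $0$. Write $g=g_0+g_1$ with $g_1(x)=g(x)\zeta((R-x)/Y)$. The derivatives of order $n$ of $v\mapsto g_0(|v|^2)$ are $O_n(R^{1-n/6})$. By Poisson summation in $\rr^{2q}$, its sum and its integral differ by $O(1)$.

For $g_1$ put $u(x)=x^{q-1}g_1(x)$ and apply Lemma \ref{sq}. Its error term contributes $O(R^{q-2}R^{1/2}Y^{3/2})=O(R^{q-1/2})$. Now apply Poisson summation in each progression. The zero frequencies add up to $\pi^q\widehat u(0)/\Gamma(q)=\int g_1(|v|^2)\,dv$, so it remains to bound
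$$\Sigma=\sum_{d,a}\frac{b(d,a)}d\sum_{j\ne0}\widehat u(j/d)\,e(aj/d).$$
For $x>0$ we have $u(R-x)=R^{q-1/2}x^{1/2}\widetilde\zeta(x/Y)$, where $\widetilde\zeta$ has bounded support and bounded derivatives. Dyadic decomposition in $x$ and integration by parts give
$$\widehat u(\xi)=e(-R\xi)A(\xi),\qquad |A^{(i)}(\xi)|\lesssim R^{q-1/2}\min(Y,|\xi|^{-1})^{3/2+i}\quad(i=0,1).$$
For $q\ge3$ it follows that $|\Sigma|\lesssim R^{q-1/2}\sum_dd^{3/2-q}\lesssim R^{q-1/2}$.

Let $q=2$. If $d>R$, no multiple of $d$ lies in the support of $u$, so the sum over $j\ne0$ equals $-\widehat u(0)$. These $d$ contribute $O(R^{3/2})$. The rest of $\Sigma$ is a combination of two sums, over $d=ln\le R$ with $l=1$ and $l=4$. On any subinterval of $[D,2D)$, the exponent pair $(\frac19,\frac{13}{18})$ (see \cite[Chapter 3]{GK91}) gives
$$\Big|\sum_ne\Big(\frac{jR}{ln}\Big)\Big|\lesssim(|j|R)^{1/9}D^{1/2}+\frac{D^2}{|j|R}.$$
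On $[D,2D)$ the weight $n^{-2}A(j/(ln))$ has supremum and variation $\lesssim D^{-2}R^{3/2}\min(Y,D/|j|)^{3/2}$. Hence the contribution of a given $j$ and a given dyadic $D\le R$ is
$$\lesssim R^{29/18}|j|^{-25/18}+R^{1/2}|j|^{-1}\min(Y,R/|j|)^{3/2}.$$
Summation over $j$ and $D$ completes the proof.
\end{proof}

\subsection{The exponential sum and weighted decoupling}

Fix $W\in C_c^\infty(\rr^2\setminus\{0\})$. For $H\ge1$, $y\in\rr^2$ and an integer $1\le d\le R$, set
$$S(H,y):=\frac1d\sum_{v\in d^{-1}\zz\times\zz}W(v/H)\,e(R|v|+y\cdot v).$$

\begin{proposition}\label{expP}
Uniformly in $d$ and $y$,
\begin{align}
|S(H,y)|&\lessapprox R^{1/10}H^{47/30}&&\text{for }1\le H\le R^{2/7},\label{low}\\
|S(H,y)|&\lessapprox R^{1/6}H^{4/3}\big(1+HR^{-4/11}\big)^{5/12}&&\text{for }R^{2/7}\le H\le R^{1/2}.\label{high}
\end{align}
\end{proposition}

The two bounds are proved in the next two subsections, using the following lemma. Write $\gamma_k(u)=(u,u^2,\dots,u^k)$.

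\begin{lemma}[Weighted decoupling]\label{dec}
Let $k\ge1$, $k(k+1)\le p<\infty$ and $C_0\ge1$. For $1\le i\le K$, let $F_i\in L^p(\rr^k)$ have spectrum within $C_0K^{-k}$ of the arc $\{\gamma_k(u):|u-i/K|\le C_0/K\}$. Then, for any positive numbers $G_i$,
$$\Big(\sum_iG_i\Big)^{1-\frac p2}\int\Big|\sum_iF_i\Big|^p\le C_\ez K^{\ez+\frac{p-k(k+1)}2}\sum_iG_i^{1-\frac p2}\int|F_i|^p,$$
where $C_\ez$ depends only on $\ez,p,C_0$.
\end{lemma}

\begin{proof}
The Bourgain--Demeter--Guth theorem \cite{BDG16}, in the form given in \cite[Theorem 1.2 and Lemma 3.6]{GLYZ21}, is the case $p=k(k+1)$ of
$$\Big\|\sum_iF_i\Big\|_p^p\le C_\ez K^{\ez+\frac{p-k(k+1)}2}\Big(\sum_i\|F_i\|_p^2\Big)^{p/2}.$$
Larger $p$ follow by the usual interpolation with the Cauchy--Schwarz bound in $L^\infty$. By H\"older's inequality, the last factor is at most $(\sum G_i)^{p/2-1}\sum G_i^{1-p/2}\|F_i\|_p^p$.
\end{proof}

With Cauchy--Schwarz in place of decoupling we get, for complex numbers $F_i$ and $p\ge2$,
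\begin{equation}\label{triv}
\Big(\sum_iG_i\Big)^{1-\frac p2}\Big|\sum_iF_i\Big|^p\le K^{\frac p2}\sum_iG_i^{1-\frac p2}|F_i|^p.
\end{equation}

\subsection{Estimates at low frequencies}

In this subsection we prove \eqref{low}. Put $Z=H^6/R\le H^{5/2}$. If $Z<H^{5/3}$, then \eqref{low} follows from the trivial bound $O(H^2)$. So let $Z\ge H^{5/3}$, which makes $H$ large, and put $N=[Z^{1/5}H^{-1/3}]\ge1$. Then
\begin{equation}\label{par}
N\le H^{1/6},\qquad N^8\le Z,\qquad Z/H^2\lesssim N^5,\qquad N^6\le Z/H,\qquad N^{15}\le Z^2H^{-5/2}.
\end{equation}
Let $f(v)=R|v|+y\cdot v$. Since $d^{-1}\zz\times\zz$ is a union of $d$ translates of $\zz^2$, it suffices to show that, for every translate $\Gamma$ of $\zz^2$,
\begin{equation}\label{goal}
\Big|\sum_{v\in\Gamma}W(v/H)e(f(v))\Big|\lessapprox H^2N^{-1/2}.
\end{equation}

For a vector $w\ne0$ let $c_j=(w\cdot\nabla)^jf/j!$ and $\tilde c_j=(w\cdot\nabla)^j|v|/j!$. Then
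$$c_j(v)=Z^{-1}H^{7-j}\,\tilde c_j(v/H)\qquad(j\ge2).$$
We have $(w\cdot\nabla)\tilde c_j=(j+1)\tilde c_{j+1}$ and $(v\cdot\nabla)\tilde c_j=(1-j)\tilde c_j$. If $w\perp v$, then $\tilde c_5=\tilde c_7=0$ and $\tilde c_4\tilde c_6\ne0$. In that case $\nabla\tilde c_4$ and $\nabla\tilde c_6$ are nonzero multiples of $v$, and $\nabla\tilde c_5$ is a nonzero multiple of $w$. Rational directions are dense. After a finite partition of unity, we may therefore assume that $W$ is supported in a small disc $D(v_0,\kappa)$ and that, for a fixed $w\in\zz^2$,
\begin{equation}\label{bilip}
(\tilde c_4,\tilde c_5)\text{ and }(\tilde c_5,\tilde c_6)\text{ are bi-Lipschitz on }D(v_0,4\kappa).
\end{equation}
Put $\Gamma_n=\Gamma\cap D(Hv_0,n\kappa H)$.

Let $X=(\rr/\zz)^4\times\rr^2$ and $c(v)=(c_1(v),\dots,c_6(v))$. When taking spectra and convolutions, we view functions on $X$ as functions on $\rr^6$. Let $H_1$ be the largest power of $K$ with $H_1|w|\le\kappa H$, and set
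$$\Lambda(\Phi):=\frac1{H_1}\sum_{v\in\Gamma_2}\ \sum_{0\le m<H_1}\Phi(c(v+mw)).$$
For $\Phi\ge0$ we have $\Lambda(\Phi)\ge\sum_{v\in\Gamma_1}\Phi(c(v))$. Call $\Phi\in L^{16}(X)$ \emph{admissible} if it is nonnegative and has spectrum in $\prod_{j=1}^6[-N^j,N^j]$.

\begin{lemma}\label{samp}
Every admissible $\Phi$ satisfies $\Lambda(\Phi)^{16}\lessapprox H^{30}ZN^6\,\|\Phi\|_{16}^{16}$.
\end{lemma}

\begin{proof}[Proof of \eqref{low}]
Let $S_N(c)=\sum_{n=1}^Ne(c_1n+\dots+c_6n^6)$. Averaging over the shifts $v\mapsto v+nw$ and using Taylor's formula, we see that the left side of \eqref{goal} is
$$\lesssim\frac1N\sum_{v\in\Gamma_1}|S_N(c(v))|+NH+\frac{H^2N^7}Z.$$
The last two terms are $O(H^2/N)$ by \eqref{par}. Let $\zeta$ be a Schwartz function with compact spectrum and with $|\zeta|\ge1$ on a large fixed interval, and put
$$\Phi_0(c)=S_N(c)\,\zeta(ZH^{-2}c_5)\,\zeta(N^6c_6).$$
By \eqref{par}, $|S_N|\le|\Phi_0|$ at the points $c(v)$, and $\Phi_0$ has spectrum in $\{|\xi_j|\lesssim N^j\}$. Choose $\omega(x)\sim(1+|x|)^{-2}$ with spectrum in $[-1,1]$, for instance an average of translates of the Fej\'er kernel. Then $\Phi=|\Phi_0|*\prod_jN^j\omega(N^jx_j)$ is admissible, and $|\Phi_0|\lesssim\Phi$ by the reproducing formula.

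Vinogradov's mean value theorem in degree four (\cite{BDG16}; see \cite[Corollary 1.3]{GLYZ21}) gives $\int|S_N|^{16}dc_1\cdots dc_4\lessapprox N^8$, uniformly in $c_5,c_6$. Hence $\|\Phi\|_{16}^{16}\lessapprox N^8H^2Z^{-1}N^{-6}$. Lemma \ref{samp} yields $\Lambda(\Phi)\lessapprox H^2N^{1/2}$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{samp}]
Let $\mathfrak C$ be the supremum of $\Lambda(\Phi)$ over admissible $\Phi$ with $\|\Phi\|_{16}=1$. It is finite by Bernstein's inequality. Fix such a $\Phi$.

\smallskip
\emph{Step 1: frequency localization.} Let $\eta=K^{-5}$. A smooth product partition of unity in frequency splits $\Phi$ into $O(\log^6R)$ pieces $\Phi_\alpha$, whose multipliers are adapted to and supported in boxes
$$\mathcal P=\{\xi:|\xi_j-\alpha_j|\le\eta\beta_j,\ 1\le j\le6\},\qquad\beta_j=\max(|\alpha_j|,H^{-50})\lesssim N^j.$$
Fix one piece, and let $\Psi=\Phi*\prod_j\eta\beta_j(1+\eta\beta_j|x_j|)^{-2}$. Then $\Psi$ is positive and admissible, and $\|\Psi\|_{16}\lesssim1$. Comparing convolution kernels, we find for all multi-indices $\iota$ that
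\begin{equation}\label{Psi}
|\partial^\iota\Phi_\alpha|\le C^{|\iota|+1}\beta^\iota\Psi,\qquad \Psi(c+x)\le\Psi(c)\prod_j(1+\eta\beta_j|x_j|)^2.
\end{equation}

For $1\le i\le7$ and $s\ge1$ put $B_i(s)=\max_{j\le6}\beta_js^{i-j}$. Let $M$ be the largest power of $K$ with $M\le H_1$ and $B_7(M)\le Z$. If $s_0$ is the power of $K$ in $[N,KN)$, then $B_i(s_0)\lesssim N^i$, so $M\ge s_0$ by \eqref{par}. Writing $B_i=B_i(M)$, we have
\begin{equation}\label{Bi}
\beta_i\le B_i\le ZM^{i-7}\quad(i\le6),\qquad\text{and}\qquad B_i\sim ZM^{i-7}\ \text{ unless }M=H_1.
\end{equation}
Since $M$ divides $H_1$, there are weights $0\le\nu(v)\le1$ such that, for every function $\phi$,
$$\Lambda(\phi)=\sum_{v\in\Gamma_3}\nu(v)\,\frac1M\sum_{0\le m<M}\phi(c(v+mw)).$$

For $m\in\zz$ define $(U^mc)_j=\sum_{i=j}^6\binom ijm^{i-j}c_i$. These maps form a group of measure-preserving automorphisms of $X$. By Taylor's formula, $c(v+mw)=U^mc(v)+x(v,m)$ for $v\in\Gamma_3$ and $0\le m\le M$, where
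\begin{equation}\label{tay}
|x_j|+M|\partial_mx_j|\lesssim M^{7-j}/Z\le1/\beta_j .
\end{equation}
Expand the entire function $\Phi_\alpha$ in its Taylor series at $U^mc(v)$, and remove each factor $x(v,m)^\iota$ by partial summation in $m$. By \eqref{Psi} and \eqref{tay}, the term of index $\iota$ costs a factor $C^{|\iota|+1}/\iota!$, which is summable. Therefore
\begin{equation}\label{red}
|\Lambda(\Phi_\alpha)|\lesssim\sup_F\sum_v\nu(v)|F(c(v))|,\qquad F=\frac1M\sum_{0\le m<M}\phi_m\circ U^m,
\end{equation}
where the supremum is over all functions $\phi_m$ on $X$ with spectrum in $\mathcal P$ and $|\phi_m|\le\Psi$. Fix such an $F$ and put
$$G=\frac1M\sum_{0\le m<M}\Psi\circ U^m,\qquad\Xi=|F|^{30}G^{-14}.$$
By \eqref{Psi} and \eqref{tay} again,
\begin{equation}\label{Gsum}
\sum_v\nu(v)G(c(v))\lesssim\Lambda(\Psi)\lesssim\mathfrak C .
\end{equation}

\smallskip
\emph{Step 2: decoupling.} For an interval $I\subset[0,M)$ of $s=K^l$ integers, define $F_I,G_I,\Xi_I$ in the same way by averaging over $m\in I$, and put $\cJ(I)=\int_X\Xi_I$. Let $I'$ run over the $K$ subintervals of length $s/K$ that partition $I$. By \eqref{triv},
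\begin{equation}\label{conv}
\cJ(I)\le\frac1K\sum_{I'}\cJ(I').
\end{equation}
In particular $\cJ(I)\le\|\Psi\|_{16}^{16}\lesssim1$ for every $I$. We claim that
\begin{equation}\label{gain}
\int_X\Xi\lessapprox\prod_{i=1}^6\min(1,N^i/B_i)\qquad\text{if }B_6>H^{-44}.
\end{equation}

Call a scale $s$ \emph{good} if there is an index $J$ with $\beta_js^{-j}\le\eta\beta_Js^{-J}$ for all $j\ne J$. At most $11\binom62$ powers of $K$ are not good. Let $s\in[K,M]$ be good. As $B_6>H^{-44}$, we have $\beta_J\ge B_6M^{-6}>H^{-50}$, and so $\beta_J=|\alpha_J|$. With $k=6-J$ we shall show that
\begin{equation}\label{step}
\cJ(I)\le C_\ez K^{\ez-k(k+1)/2}\,\frac1K\sum_{I'}\cJ(I').
\end{equation}
For $k=0$ this is \eqref{conv}. Let $k\ge1$. After composing with a power of $U$, we may assume that $I=[0,s)$. For $c\in X$ and $z\in\rr^k$ put
$$c^z=c+\sum_{i=J+1}^6\frac{z_{i-J}}{\binom iJ\alpha_Js^{i-J}}\,\mathbf e_i .$$
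For $m\in I$, the $J$-th coordinate of $U^mc^z-U^mc$ is $z\cdot\gamma_k(m/s)/\alpha_J$. For $j\ne J$, its $j$-th coordinate is $O_*(|z|s^{J-j}/\beta_J)=O_*(\eta|z|/\beta_j)$.

It follows that $z\mapsto\phi_m(U^mc^z)$ has spectrum in $\gamma_k(m/s)+O_*(\eta)$. It also follows, by \eqref{Psi}, that $G_{I'}(c^z)/G_{I'}(c)$ and its reciprocal are $O_*((1+\eta|z|)^{12})$. Let $\zeta$ be a Schwartz function on $\rr^k$ with compact spectrum and with $|\zeta|\ge1$ on the unit ball. Apply Lemma \ref{dec} with $p=30$ to the functions $\zeta(\eta z)F_{I'}(c^z)$ and the numbers $G_{I'}(c)$. This gives
$$\int_{|z|\le1/\eta}\Xi_I(c^z)\,dz\le C_\ez K^{\ez-k(k+1)/2}\,\frac1K\sum_{I'}\int_{\rr^k}\frac{\Xi_{I'}(c^z)}{(1+\eta|z|)^{6}}\,dz .$$
Integration over $c\in X$ proves \eqref{step}.

At a good scale $B_i(s/K)\ge K^{J-i}B_i(s)$, and hence
$$K^{-k(k+1)/2}\le\prod_{i=1}^6\min\big(1,B_i(s/K)/B_i(s)\big).$$
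At the boundedly many other scales this product is at least $K^{-36}$, and we use \eqref{conv}. Take $K$ so large that $C_\ez\le K^\ez$, and iterate from $s=M$ down to intervals of length $s_0$. The ratios telescope and $B_i(s_0)\lesssim N^i$, so we obtain \eqref{gain}.

\smallskip
\emph{Step 3: sampling.} We next prove that
\begin{equation}\label{Xisum}
\sum_{v\in\Gamma_3}\Xi(c(v))\lessapprox ZN^6 .
\end{equation}
The spectrum of $F$ lies in $\{|\xi_i|\lesssim B_i\}$, and $G(c+x)\lesssim G(c)\prod_i(1+B_i|x_i|)^{12}$. The reproducing formula for $F$, with a Schwartz kernel, and H\"older's inequality give
$$\Xi(c)\lesssim\int_{\rr^6}\Xi(c+x)\prod_{i=1}^6\frac{B_i}{(1+B_i|x_i|)^{2}}\,dx .$$
Let $\mathfrak m$ be the largest number of $v\in\Gamma_3$ for which $c(v)$ lies in the image in $X$ of a single translate of $\prod_i[0,1/B_i]$. Tiling $\rr^6$ by such translates, we get
$$\sum_{v\in\Gamma_3}\Xi(c(v))\lesssim\mathfrak m\,B_5B_6\prod_{i\le4}(1+B_i)\int_X\Xi .$$
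If $B_6\le H^{-44}$, then $B_i\le H^{-44}$ for all $i\le6$, and the right side is $O(1)$. Otherwise \eqref{gain} applies, and \eqref{Xisum} reduces to
\begin{equation}\label{E}
E:=\mathfrak m\,\min(B_5,N^5)\prod_{i\le4}\min(1+B_i,N^i)\lesssim Z .
\end{equation}

Put $a_j(v)=H\tilde c_j(v/H)=ZH^{j-6}c_j(v)$. By \eqref{bilip}, the maps $(a_4,a_5)$ and $(a_5,a_6)$ are uniformly bi-Lipschitz. Suppose that $M<H_1$. For the points counted by $\mathfrak m$, \eqref{Bi} confines $a_6$ and $a_5$ to intervals of lengths $O(M)$ and $O(M^2/H)$. It also confines $a_4$ to an interval of length $O(M^3/H^2)$ modulo $Z/H^2$.

If $M\le H^{1/2}$, these points form a set of diameter $O(M)$. So $a_4$ lies in $O(1+MH^2/Z)$ intervals of bounded length, while $a_5$ lies in one. Hence $\mathfrak m\lesssim H^{5/2}/Z$, and $E\le\mathfrak mN^{15}\lesssim Z$ by \eqref{par}.

If $M>H^{1/2}$, the conditions on $a_5$ and $a_6$ give $\mathfrak m\lesssim M^3/H$. This bound also holds, trivially, when $M=H_1$. By \eqref{Bi} we have $B_1,B_2\le1$ and
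$$E\lesssim\frac{M^3}H\Big(1+\frac Z{M^4}\Big)\min\Big(1+\frac Z{M^3},N^4\Big)\min\Big(\frac Z{M^2},N^5\Big)\lesssim
\begin{cases}ZN^9/(HM),&M^4\le Z,\\ ZN^5/H,&M^3\le Z<M^4,\\ ZM/H,&Z<M^3.\end{cases}$$
Since $N\le H^{1/6}$, each of these is $O(Z)$. This proves \eqref{E}, and hence \eqref{Xisum}.

\smallskip
\emph{Step 4: conclusion.} By H\"older's inequality, \eqref{Xisum} and \eqref{Gsum},
$$\sum_v\nu|F|\le\Big(\sum_v\nu\,\Xi\Big)^{\frac1{30}}\Big(\sum_v\nu\,G\Big)^{\frac{14}{30}}\Big(\sum_v\nu\Big)^{\frac12}\lessapprox(ZN^6)^{\frac1{30}}\,\mathfrak C^{\frac{14}{30}}H,$$
where $F,\Xi,G$ are evaluated at $c(v)$. Insert this in \eqref{red}, sum over $\alpha$, and take the supremum over $\Phi$. We obtain $\mathfrak C^{30}\lessapprox ZN^6\mathfrak C^{14}H^{30}$, which proves the lemma.
\end{proof}

\subsection{Estimates at high frequencies}

In this subsection we prove \eqref{high}. Put $T=RH$ and $V=dH^2$. Let $\cX$ be the space of pairs $x=(L,\chi)$, where $L\subset\rr^2$ is a lattice of covolume $1/V$ and $\chi$ is a unitary character of $L$. Let $dx$ be the probability measure formed from the $SL_2(\rr)$-invariant measure on lattices and Haar measure on characters. For $f\in C_c^\infty(\rr^2\setminus\{0\})$ set
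$$\Theta f(x)=\sum_{v\in L}\chi(v)f(v).$$
Orthogonality of characters and Siegel's mean value formula \cite{Sie45} give
\begin{equation}\label{sie}
\int_\cX|\Theta f|^2\,dx=V\int_{\rr^2}|f|^2 .
\end{equation}
Let $L^\chi=\{p\in\rr^2:\chi(v)=e(-p\cdot v)\text{ on }L\}$, which is a coset of the dual lattice. Poisson summation reads $\Theta f(x)=V\sum_{p\in L^\chi}\widehat f(p)$.

For $\bg\in SL_2(\rr)$ and $\tau\in\rr^2$, let $(\bg,\tau)x$ be the lattice $\bg L$ with the character $\bg v\mapsto\chi(v)e(\tau\cdot v)$. This map preserves $dx$, and it carries $L^\chi$ to $\bg^{-\top}(L^\chi-\tau)$. Our sum is $S(H,y)=d^{-1}\Theta f(x_0)$, where
\begin{equation}\label{fdef}
f(v)=W(v)e(T|v|),
\end{equation}
and $x_0$ consists of $L_0=H^{-1}(d^{-1}\zz\times\zz)$ and the character $e(Hy\cdot v)$.

Let $\lambda=R^\ez$, and choose $\delta=2\pi K^{-n}$, with $n$ an integer, such that
$$\lambda\le\frac{\delta}{\max(T^{-1/2},H^{-2})}<K\lambda .$$
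Put $\sigma=T\delta^2\ge\lambda^2$. For $0\le j<K^n$ let $\theta_j=(\cos j\delta,\sin j\delta)$; there are fewer than $R$ such directions. We introduce the mutually dual norms
$$\|v\|_j=\max(|v\cdot\theta_j|,\delta^{-1}|v\cdot\theta_j^\perp|),\qquad\|p\|_j^*=|p\cdot\theta_j|+\delta|p\cdot\theta_j^\perp|,$$
and the weights
\begin{gather*}
n_j(x)=\sum_{v\in L}(1+\|v\|_j)^{-10}\ge1,\qquad m_j(x)=V\delta\sum_{p\in L^\chi}\big(1+\sigma^{-1}\|p-T\theta_j\|_j^*\big)^{-10},\\
G_j=\min(n_j,m_j)^2+R^{-10}n_j^3,\qquad G=\sum_jG_j .
\end{gather*}
The term $R^{-10}n_j^3$ serves only to absorb error terms for lattices with a very short vector.

\begin{lemma}\label{moment}
For $f$ as in \eqref{fdef}, we have $\int_\cX|\Theta f|^{12}G^{-5}\,dx\lessapprox V$.
\end{lemma}

\begin{proof}
After splitting $W$ into $O(1)$ pieces, we may assume that $|v|=r+O_*(K^{-3})$ on its support, for some fixed $r>0$. By a smooth angular partition of unity write $W=\sum_jW_j$, with $W_j$ supported in $|\arg v-j\delta|\le\delta$. Let $f_j=W_j\,e(T|\cdot|)$. We shall use the identity
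\begin{equation}\label{phis}
T(|v|-v_1)=Ts^2\phi_s(a,b)\ \text{ for }v=(a,sb),\qquad\phi_s(a,b)=\frac{b^2}{a+\sqrt{a^2+s^2b^2}}.
\end{equation}
For $a$ near $r$ and $|b|=O_*(1)$ we have $\phi_s=b^2/(2a)+O_*(s^2)$, and likewise for each derivative.

Clearly $|\Theta f_j|\lesssim n_j$. Using \eqref{phis} with $s=\delta$ in the frame $(\theta_j,\theta_j^\perp)$ and integrating by parts, we get $|\widehat f_j(p)|\lesssim\delta(1+\sigma^{-1}\|p-T\theta_j\|_j^*)^{-10}$. Hence also $|\Theta f_j|\lesssim m_j$.

For a block $I$ of $K^l$ consecutive indices put $f_I=\sum_{j\in I}f_j$, $G_I=\sum_{j\in I}G_j$ and $\cJ(I)=\int_\cX|\Theta f_I|^{12}G_I^{-5}$. Since $|\Theta f_j|^2\lesssim G_j$, \eqref{sie} gives
\begin{equation}\label{base}
\cJ(\{j\})\lesssim V\delta .
\end{equation}
Let $I'$ run over the $K$ sub-blocks of $I$. We claim that, if $l\ge1$ and $s:=K^l\delta\le K^{-2}$, then
\begin{equation}\label{step2}
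\cJ(I)\le C_\ez K^\ez\sum_{I'}\cJ(I')+O(R^{-10}).
\end{equation}
The lemma follows from this claim. Indeed, take $K$ with $C_\ez\le K^\ez$, use \eqref{triv} at the three scales $s>K^{-2}$, iterate \eqref{step2}, and sum \eqref{base} over $j$.

To prove \eqref{step2}, rotate the coordinates so that $I=\{0,\dots,K^l-1\}$. Let $P=Ts^2\ge\lambda^2$. For $z\in\rr^3$ with $|z|\le\lambda$ put
$$\bg_z=\begin{pmatrix}\exp(-z_2/P)&z_3/(Ps)\\0&\exp(z_2/P)\end{pmatrix},\qquad
\tau_z=T(\mathrm{Id}-\bg_z^\top)\mathbf e_1+\frac{z_1}s\mathbf e_2,\qquad x^z=(\bg_z,\tau_z)x .$$

We first check that the weights hardly change. In the coordinates $v=(a,sb)$, the matrix $\bg_z$ acts by
\begin{equation}\label{act}
(a,b)\mapsto(a_z,b_z):=\big(a\exp(-z_2/P)+bz_3/P,\ b\exp(z_2/P)\big).
\end{equation}
So for $j\in I$, the operator norm of $\bg_z-\mathrm{Id}$ with respect to $\|\cdot\|_j$ is $O(\lambda s/(P\delta))=O(1/\lambda)$. The same holds for the transpose with respect to $\|\cdot\|_j^*$. Moreover, if $p'=\bg_z^{-\top}(p-\tau_z)$, then
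$$\bg_z^\top(p'-T\theta_j)-(p-T\theta_j)=T(\bg_z^\top-\mathrm{Id})(\mathbf e_1-\theta_j)-\frac{z_1}s\mathbf e_2 .$$
Since $\mathbf e_1-\theta_j=(O(s^2),O(s))$, this vector is $(O(\lambda),O(\lambda/s))$. Its $\|\cdot\|_j^*$-norm is thus $O(\lambda)=O(\sigma/\lambda)$. Consequently
\begin{equation}\label{const}
G_j(x^z)=(1+O(1/\lambda))\,G_j(x)\qquad(j\in I,\ |z|\le\lambda).
\end{equation}

Next we locate the spectrum in $z$. By \eqref{phis} and \eqref{act},
$$\Theta f_j(x^z)=\sum_{v\in L}\chi(v)W_j(\bg_zv)\,e(\varphi_v(z)),\qquad\varphi_v(z)=Ta+z_1b+P\phi_s(a_z,b_z).$$
Only $O(n_j(x))$ vectors $v$ contribute for some $|z|\le\lambda$. They satisfy $a=r+O_*(K^{-3})$ and $u:=b/a=j\delta/s+O_*(1/K)$. Differentiation gives
$$\nabla\varphi_v(0)=\big(b,\ b\,\partial_b\phi_s-a\,\partial_a\phi_s,\ b\,\partial_a\phi_s\big)=r\big(u,\tfrac32u^2,-\tfrac12u^3\big)+O_*(K^{-3}).$$
The main term is a fixed linear image of $\gamma_3(u)$.

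The derivatives of $\varphi_v$ of order $i\ge2$ are $O_i(P^{1-i})=O_i(\lambda^{-i})$. The $z$-derivatives of $W_j(\bg_zv)$ of order $i$ are $O_i((s/(P\delta))^i)=O_i(\lambda^{-i})$. Fix a nonzero smooth function $\zeta$ supported in the unit ball of $\rr^3$. Then
$$\zeta(z/\lambda)W_j(\bg_zv)e(\varphi_v(z))=e(z\cdot\nabla\varphi_v(0))\,A(z/\lambda),$$
where $A$ ranges over a bounded subset of $C_c^\infty(\rr^3)$. Truncate $\widehat A$ smoothly to $|\xi|\le\lambda K^{-3}$. As $\lambda=R^\ez$, this changes the function by $O(R^{-100})$ in $L^{12}(\rr^3)$.

Thus, after a linear change of variables, the functions $\zeta(z/\lambda)\Theta f_{I'}(x^z)$ satisfy the hypotheses of Lemma \ref{dec} with $k=3$, up to errors of $L^{12}$-norm $O(R^{-99}n_{I'})$. Here $n_{I'}=\max_{j\in I'}n_j(x)\ge1$. Since $G_I(x)\ge G_{I'}(x)\ge R^{-10}n_{I'}^3$, Lemma \ref{dec} with $p=12$ gives, uniformly in $x$,
$$\int|\zeta(z/\lambda)|^{12}\frac{|\Theta f_I(x^z)|^{12}}{G_I(x)^5}\,dz\le C_\ez K^\ez\sum_{I'}\int|\zeta(z/\lambda)|^{12}\frac{|\Theta f_{I'}(x^z)|^{12}}{G_{I'}(x)^5}\,dz+O(R^{-10}).$$
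By \eqref{const} we may evaluate the weights at $x^z$ instead of $x$. Integrating over $\cX$, and using that $x\mapsto x^z$ preserves the measure, we obtain \eqref{step2}.
\end{proof}

Let $\mathcal C\subset\cX$ be the set of points $(\bg,\tau)x_0$ with
\begin{equation}\label{cell}
\bg=\mathbf k\exp(\mathbf a/T),\qquad\mathbf k\in SO(2),\qquad\|\mathbf a\|\le\tfrac14,\qquad|\tau|\le\tfrac14,
\end{equation}
where $\mathbf a$ is a symmetric matrix of trace zero.

\begin{lemma}\label{weight}
On $\mathcal C$ we have $G\lessapprox d^2H^2(1+HR^{-4/11})$.
\end{lemma}

\begin{proof}
We begin with a collinearity count; compare the proof of \cite[Theorem 2.17]{BD15}. Let $\Gamma$ be a translate of $\mathbf h\zz^2$, where $\mathbf h\in SL_2(\rr)$ and $\|\mathbf h\|\le2$. Let $\ell\ge1$. For each $j$ let $Q_j$ be any $\ell\times\ell\delta$ rectangle with long side parallel to $\theta_j$, and put $N_j=\#(\Gamma\cap Q_j)$. Then
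\begin{equation}\label{count}
\sum_jN_j^2\lesssim(1+\ell^2\delta)^2\big(\#\{j:N_j>0\}+\ell^2\log2\ell\big).
\end{equation}
To see this, cut $Q_j$ into $O(1+\ell^2\delta)$ rectangles of area less than $1/2$, and let the fullest one contain $N_j'$ points of $\Gamma$. These points are collinear. If $N_j'\ge2$, they form a progression with some difference $w\in\mathbf h\zz^2$, $0<|w|\le2\ell$, and
$$N_j'\lesssim\frac\ell{|w|}\min\Big(1,\frac\delta{|\sin\angle(w,\theta_j)|}\Big).$$
The squares of the right side sum to $O(\ell^2/|w|^2)$ over $j$, and then to $O(\ell^2\log2\ell)$ over $w$. This proves \eqref{count}. The same bound holds with $\theta_j^\perp$ in place of $\theta_j$.

Now let $(L,\chi)=(\bg,\tau)x_0\in\mathcal C$. The lattice $HL$ is a union of $d$ translates of $\bg\zz^2$. In particular $n_j\lesssim V\le R^2$, so $R^{-10}\sum_jn_j^3\lesssim1$.

Suppose that $H\le R^{1/3}$, so that $\delta\sim\lambda H^{-2}$. For $i\ge0$, apply \eqref{count} with $\ell=2^{i+1}H$ to each of the $d$ translates. It shows that the numbers $\#\{v\in L:\|v\|_j\le2^i\}$ have square sum $\lessapprox2^{8i}d^2H^2$. Minkowski's inequality then gives $\sum_jn_j^2\lessapprox d^2H^2$.

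Suppose that $H>R^{1/3}$, so that $\sigma\sim\lambda^2$. The set $H^{-1}L^\chi$ lies in a translate $\Gamma$ of $\bg^{-\top}\zz^2$. Let $\kappa=2^i\sigma$ with $i\ge0$. The condition $\|Hp-T\theta_j\|_j^*\le\kappa$ places $p$ in an $\ell\times\ell\delta$ rectangle $Q_j$ centred at $R\theta_j$, with long side parallel to $\theta_j^\perp$, where
$$\ell=2\kappa/(H\delta)\ge1,\qquad\ell^2\le4\kappa^2R/H,\qquad\ell^2\delta\le4\kappa^2 .$$
A point belongs to $O(1+\ell/(R\delta))=O(\kappa)$ of these rectangles. Every $p\in Q_j$ satisfies $|\bg^\top p|^2=R^2+O(\kappa^2R/H)$, and $\bg^\top\Gamma$ is a translate of $\zz^2$.

By Huxley's theorem \cite{Hux03}, a disc of radius $\rho$ contains $\pi\rho^2+O(1+\rho^{7/11})$ integer points, uniformly in its centre. (His exponent is $131/208+\ez$, which is smaller.) Hence
$$\#\{j:N_j>0\}\lesssim\kappa^3(R/H+R^{7/11}),$$
and \eqref{count} gives $\sum_jN_j^2\lessapprox\kappa^7(R/H+R^{7/11})$. By Minkowski's inequality,
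$$\sum_jm_j^2\lessapprox V^2\delta^2(R/H+R^{7/11})\lessapprox d^2H^2(1+HR^{-4/11}).$$
In both cases the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{high}]
Regard $\Theta f((\bg,\tau)x_0)$ as a function of the five parameters $(\mathbf k,\mathbf a,\tau)$ in \eqref{cell}. Each first derivative is a linear combination, with bounded coefficients, of functions $\Theta\tilde f((\bg,\tau)x_0)$. Here $\tilde f=\widetilde We(T|\cdot|)$, and $\widetilde W$ is one of
$$W,\qquad v_iW,\qquad v_i\partial_jW,\qquad v_iv_jW/|v| .$$
Indeed, rotations fix the phase $T|v|$, and a derivative in $\mathbf a$ carries a factor $1/T$. By the Sobolev embedding $W^{1,12}\subset L^\infty$ in dimension five,
$$|\Theta f(x_0)|^{12}\lesssim\sum_{\tilde f}\int|\Theta\tilde f((\bg,\tau)x_0)|^{12}\,d\mathbf k\,d\mathbf a\,d\tau .$$

In these coordinates $dx$ has density $\sim T^{-2}V^{-1}$. The parametrization also has bounded multiplicity. To check this, suppose that $\bg L_0=\bg'L_0$, and let $\mathbf h=\bg^{-1}\bg'$. Then $\mathbf h$ is within $O(1/T)$ of a rotation, and it preserves $L_0$. Thus $h_{11},h_{21},h_{22}$ are bounded integers, while $h_{12}\in d^{-1}\zz$ and $h_{12}=-h_{21}+O(1/T)$. As $d\le T$, there are $O(1)$ choices of $\mathbf h$. For a given $\bg$, distinct $\tau$ give distinct characters, because the dual of $L_0$ is $H(d\zz\times\zz)$.

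Lemmas \ref{moment} and \ref{weight} now give
\begin{align*}
|d\,S(H,y)|^{12}&\lesssim VT^2\,\sup_{\mathcal C}G^5\,\sum_{\tilde f}\int_\cX|\Theta\tilde f|^{12}G^{-5}\,dx\\
&\lessapprox V^2T^2(dH)^{10}(1+HR^{-4/11})^5=d^{12}R^2H^{16}(1+HR^{-4/11})^5 .
\end{align*}
This is \eqref{high}, and the proof of Proposition \ref{expP} is complete.
\end{proof}

\subsection{Estimates of the $\psi$-sum}

\begin{lemma}\label{psiL}
Uniformly for integers $a$ and $1\le d\le R$, and for $0<B\le R$,
$$\Big|\sum_{\substack{0<m\le B\\ m\equiv a\,(d)}}\psi\big(\sqrt{R^2-m^2}\big)\Big|\lessapprox R^{13/21}.$$
\end{lemma}

\begin{proof}
Estimating the last terms trivially, we may assume that $B\le R-R^{13/21}$. It then suffices to treat each of the intervals
$$I=(0,B]\cap\Big(R-\frac R{A^2},\,R-\frac R{4A^2}\Big],\qquad A=1,2,4,\ldots,\quad A\le R^{4/21}.$$
We may suppose that $|I|\ge d$, since otherwise there is at most one term. On $I$ we have
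$$|g'|\lesssim A,\qquad-g''\sim A^3/R,\qquad|g^{(i)}|\lesssim(A^3/R)\,|I|^{2-i}\quad(i=3,4).$$

Let $\Delta=AR^{-8/21}$. For $0\le u\le1$,
$$\psi(x+\Delta u)-\Delta\le\psi(x)\le\psi(x-\Delta u)+\Delta .$$
Average these inequalities against a fixed smooth probability density in $u$, and expand in Fourier series. The terms $\pm\Delta$ contribute $O(R^{13/21})$. The frequencies $|h|>H_0:=[R^{2/5}/A]$ are negligible, since $H_0\Delta\gtrsim R^{2/105}$. So it suffices to bound, uniformly in $u\in\rr$,
\begin{equation}\label{hs}
\sum_{1\le h\le H_0}\frac{e(uh)}h\sum_{n:\ a+dn\in I}e\big(hg(a+dn)\big).
\end{equation}

We use the $B$-process \cite[Theorem 8.16]{IK04}. It states that if $-\varphi''\sim\Lambda$ and $|\varphi^{(i)}|\lesssim\Lambda|J|^{2-i}$ for $i=3,4$ on an interval $J$, then
$$\sum_{n\in J}e(\varphi(n))=\sum_{k\in-\varphi'(J)}\frac{e(\varphi(n_k)+kn_k-1/8)}{|\varphi''(n_k)|^{1/2}}+O\big(\Lambda^{-1/2}+\log(2+\Lambda|J|)\big),$$
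where $\varphi'(n_k)=-k$. Take $\varphi(n)=hg(a+dn)$, so that $\Lambda=hd^2A^3/R$, and put $v=(k/d,h)$. Then
$$a+dn_k=\frac{Rv_1}{|v|},\qquad\varphi(n_k)+kn_k=R|v|-av_1,\qquad|\varphi''(n_k)|^{-1/2}=\frac{R^{1/2}h}{d\,|v|^{3/2}}.$$
Hence \eqref{hs} equals
\begin{equation}\label{dual}
e(-1/8)\frac{R^{1/2}}d\sum_{v\in(d^{-1}\zz\times\zz)\cap\Omega}|v|^{-3/2}e(R|v|-av_1+uv_2)+O(R^{1/2}),
\end{equation}
where $\Omega=\{\frac12\le v_2\le H_0+\frac12,\ \alpha v_2\le v_1\le\beta v_2\}$ for some $0\le\alpha<\beta\lesssim A$. In particular $1\le|v|\lesssim R^{2/5}$ in the sum.

The indicator of $\Omega$ is the product of the values of $\mathbf 1_{[0,R]}$ at the four affine forms $v_2-\frac12$, $H_0+\frac12-v_2$, $v_1-\alpha v_2$ and $\beta v_2-v_1$. Mollify $\mathbf 1_{[0,R]}$ at scale $R^{-2}$. This alters $O(1)$ terms for each $h$, so it changes \eqref{dual} by $O(R^{1/2})$. The Fourier transform of the mollified function has $L^1$-norm $O(\log R)$.

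Now write $|v|^{-3/2}=\sum_HH^{-3/2}W(v/H)$ with a fixed $W$ and dyadic $1\le H\lesssim R^{2/5}$, and apply Fourier inversion to the four cutoffs. This bounds \eqref{dual} by
$$\lessapprox R^{1/2}+\max_H\,\sup_y\,R^{1/2}H^{-3/2}|S(H,y)| .$$
By Proposition \ref{expP},
$$R^{1/2}H^{-3/2}|S(H,y)|\lessapprox
\begin{cases}R^{3/5}H^{1/15},&1\le H\le R^{2/7},\\ R^{2/3}H^{-1/6}+R^{17/33}H^{1/4},&R^{2/7}\le H\lesssim R^{2/5}.\end{cases}$$
Since $\frac35+\frac2{105}=\frac23-\frac1{21}=\frac{13}{21}$ and $\frac{17}{33}+\frac1{10}<\frac{13}{21}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{mainT}}

We may assume that $t$ is large. By Lemma \ref{sq},
$$\sum_{0<m\le R}r_{2q}(m)\psi(g(m))=\frac{\pi^q}{\Gamma(q)}\sum_{d,a}b(d,a)\sum_{\substack{0<m\le R\\ m\equiv a\,(d)}}m^{q-1}\psi(g(m))+O(R^{q-1}).$$
For $d>R$ the inner sum has at most one term. It has none when $a=0$, which is the only class that occurs for $q=2$. These $d$ therefore contribute $O(R^{q-1})$. By partial summation and Lemma \ref{psiL}, the remaining $d$ contribute
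$$\lessapprox R^{q-1+\frac{13}{21}}\sum_{d\le R}d^{1-q}\lessapprox R^{q-1+\frac{13}{21}} .$$
The error terms in Lemma \ref{slice} are smaller, because $\frac12<\frac{11}{18}<\frac{13}{21}$. Recalling that $R=t^2$, we conclude that
$$|\cE_q(t)|\lessapprox t^{2q-2+\frac{26}{21}}=t^{2q-1+\frac5{21}} .$$
As $\ez>0$ is arbitrary, this proves Theorem \ref{mainT}. \qed

\begin{thebibliography}{99}

\bibitem{BD15} J. Bourgain and C. Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math.} 182 (2015), 351--389.

\bibitem{BDG16} J. Bourgain, C. Demeter and L. Guth. Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three. \emph{Ann. of Math.} 184 (2016), 633--682.

\bibitem{CGZZ26} X. Cen, X. Gao, C. Zhang and J. Zhang. A new bound for the Gauss circle problem. arXiv:2610.21730.

\bibitem{GGW24} S. Gan, S. Guo and H. Wang. A restricted projection problem for fractal sets in $\rr^n$. \emph{Camb. J. Math.} 12 (2024), 535--561.

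\bibitem{GNT15} R. Garg, A. Nevo and K. Taylor. The lattice point counting problem on the Heisenberg groups. \emph{Ann. Inst. Fourier} 65 (2015), 2199--2233.

\bibitem{Gat17} Y. A. Gath. On the best possible exponent for the error term in the lattice point counting problem on the first Heisenberg group. arXiv:1710.02995.

\bibitem{Gat22} Y. A. Gath. On an analogue of the Gauss circle problem for the Heisenberg groups. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (2022); arXiv:1912.06263.

\bibitem{GK91} S. W. Graham and G. Kolesnik. \emph{Van der Corput's Method of Exponential Sums}. Cambridge University Press, 1991.

\bibitem{GLYZ21} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich. A short proof of $\ell^2$ decoupling for the moment curve. \emph{Amer. J. Math.} 143 (2021); arXiv:1912.09798.

\bibitem{GIOW20} L. Guth, A. Iosevich, Y. Ou and H. Wang. On Falconer's distance set problem in the plane. \emph{Invent. Math.} 219 (2020), 779--830.

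\bibitem{Har20} G. H. Hardy. On the representation of a number as the sum of any number of squares, and in particular of five. \emph{Trans. Amer. Math. Soc.} 21 (1920), 255--284.

\bibitem{HB17} D. R. Heath-Brown. A new $k$-th derivative estimate for exponential sums via Vinogradov's mean value. \emph{Proc. Steklov Inst. Math.} 296 (2017); arXiv:1601.04493.

\bibitem{Hux03} M. N. Huxley. Exponential sums and lattice points III. \emph{Proc. London Math. Soc.} 87 (2003), 591--609.

\bibitem{IK04} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem{IM88} H. Iwaniec and C. J. Mozzochi. On the divisor and circle problems. \emph{J. Number Theory} 29 (1988), 60--93.

\bibitem{LY23} X. Li and X. Yang. An improvement on Gauss's circle problem and Dirichlet's divisor problem. arXiv:2308.14859.

\bibitem{MO25} D. Maldague and A. Ortiz. Tangency counting for well-spaced circles. arXiv:2504.14118.

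\bibitem{Mao26} S.-C. Mao. Lattice point counting problems on step-two nilpotent Lie groups. arXiv:2605.26033.

\bibitem{MY26} S.-C. Mao and S. Yang. Lattice point counting in Cygan--Kor\'anyi balls on Heisenberg groups. arXiv:2607.10971.

\bibitem{PS07} M. Pramanik and A. Seeger. $L^p$ regularity of averages over curves and bounds for associated maximal operators. \emph{Amer. J. Math.} 129 (2007), 61--103.

\bibitem{Ran77} R. A. Rankin. \emph{Modular Forms and Functions}. Cambridge University Press, 1977.

\bibitem{Sie45} C. L. Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.} 46 (1945), 340--347.

\end{thebibliography}

\end{document}
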